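# K-semistable reduction for non-anticanonical polarizations on varieties of Fano type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove K-semistable reduction for polarized varieties $(X,L)$ of Fano type such that $-K_X-\frac{n}{n+1}\mu L$ is big, where $n=\dim X$ and $\mu=-K_X\cdot L^{n-1}/L^n$. In particular, a one-parameter family of constant scalar curvature Kähler manifolds with such a polarization has, after base change, a normal K-semistable limit of Fano type. The limit minimizes the CM degree. We also prove a boundedness theorem for these K-semistable varieties.

## 1. Introduction

In [Od12], Odaka formulated the K-moduli conjecture, which predicts projective moduli spaces of K-polystable polarized varieties. They would compactify the moduli spaces of constant scalar curvature Kähler (cscK) manifolds constructed by Fujiki–Schumacher [FS90]. The compactness part of the conjecture is the problem of *K-semistable reduction*: can a family of K-semistable polarized varieties over a punctured curve be completed, after a finite base change, by a K-semistable fiber?

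For canonical polarizations the answer comes from the minimal model program, and Wang–Xu [WX14] showed that the limit minimizes the CM degree. For Kähler–Einstein Fano manifolds, algebraic limits were obtained by Donaldson–Sun [DS14]. The general Fano case was settled by Liu–Xu–Zhuang, building on work of Blum–Halpern-Leistner–Liu–Xu.

Let $\mathfrak o$ be the local ring of a smooth complex curve at a point $0$, with fraction field $K$.

**Theorem 1.1** ([BHLX21], [LXZ22, Theorem 1.3]). *Let $(X,B)$ be a geometrically K-semistable log Fano pair over $K$. After a finite base change, $X$ extends to a normal flat projective $\mathfrak o$-scheme $\hat{\mathcal X}$ with the following properties, where $\hat B$ is the closure of $B$. The divisor $-(K_{\hat{\mathcal X}}+\hat B)$ is $\mathbb Q$-Cartier and ample, the central fiber $\hat F$ is a normal variety, and $(\hat F,\hat B|_{\hat F})$ is a K-semistable log Fano pair.*

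Much less is known when $L$ is not proportional to $K_X$. Hashizume–Hattori [HH25] constructed moduli of Calabi–Yau fibrations over curves with adiabatic polarizations. Limits of cscK surfaces under a non-collapsing hypothesis are studied in [ZZ26, NC26]. To my knowledge, the problem has been open for Fano manifolds of dimension at least three with a polarization other than the anticanonical one, even one arbitrarily close to it.

### 1.1. K-semistable reduction

A *polarized variety* $(X,L)$ is a normal projective variety of dimension $n$ with an ample $\mathbb Q$-Cartier Weil divisor. We do not assume that $K_X$ is $\mathbb Q$-Cartier. Put $V=L^n$ and $\mu=-K_X\cdot L^{n-1}/V$.

For $\lambda\in\mathbb Q$, we call $(X,L)$ *$\lambda$-admissible* if $X$ is of Fano type, there is an effective $\mathbb Q$-divisor $\Delta\sim_{\mathbb Q}-K_X-\lambda L$, and
$$g:=(n+1)\lambda-n\mu>0. \tag{1.1}$$
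For $X$ of Fano type, such a $\lambda$ exists exactly when $-K_X-\frac{n}{n+1}\mu L$ is big. We then call $(X,L)$ *admissible*. Since $\Delta\cdot L^{n-1}\geq0$, we have $\lambda\leq\mu$, and so $0<g\leq\lambda$.

On a Fano manifold the admissible polarizations form an open cone containing $-K_X$. The threshold $\frac{n}{n+1}\mu$ appears in the toric criterion of Zhou–Zhu [ZZ08] and in Dervan's $\alpha$-invariant criterion [De15].

We use K-semistability with respect to arcs [Do12, DR24], recalled in Section 2.2. It implies K-semistability, and the two notions agree for manifolds (Proposition 5.1).

**Theorem 1.2.** *Let $(X,L)$ be a polarized variety over $K$ which is $\lambda$-admissible and arc K-semistable over $\overline K$. After a finite base change, $(X,L)$ has a model such that:*

1. *the central fiber is a normal, $\lambda$-admissible polarized variety;*
2. *the central fiber is arc K-semistable, and in particular K-semistable;*
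3. *the CM degree is minimal among all models over all finite base changes.*

The pair $(X,\Delta)$ turns out to be log Fano. Theorem 1.1 does not apply to it directly, because $\Delta$ is an auxiliary choice and $(X,\Delta)$ need not be K-semistable.

The main idea comes from Nakamura's work [Na26] on weighted cscK metrics, which extends that of Hisamoto–Nakamura [HN24]. There the Mabuchi functional is compared with a Ding functional carrying a weight, which for extremal metrics is $n+1$ minus the scalar curvature. When this weight is positive, the Mabuchi functional stays bounded above along the continuity path of a Monge–Ampère equation [Na26, Proposition 3.3 and Theorem 4.2].

We carry this mechanism over to degenerating families. The weight is the number $g$, and the Mabuchi functional becomes the CM degree. The solution of the Monge–Ampère equation becomes the limit, given by Theorem 1.1, of a pair twisted by divisors that are general on a given model. The crucial step, Theorem 4.1, is that passing to this limit does not increase the CM degree of $(X,L)$.

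### 1.2. Application to families of cscK manifolds

**Corollary 1.3.** *Consider a smooth polarized family over a punctured complex curve. Suppose that uncountably many fibers are admissible and K-semistable; for instance, they may be admissible and carry cscK metrics. After a finite base change, the family extends over the puncture with a normal, admissible, K-semistable fiber.*

### 1.3. Boundedness

The next result extends Jiang's boundedness theorem [Ji20] to admissible polarizations. It applies to the limits in Theorem 1.2, since they have the same $n$, $V$ and $g$ as the generic fiber.

**Theorem 1.4.** *Fix $n$, $V$ and $g_0>0$. There is an integer $k$ such that $kL$ is very ample for every K-semistable $\lambda$-admissible $(X,L)$ of dimension $n$ with $L^n=V$ and $g\geq g_0$. In particular, these polarized varieties form a bounded family.*

We do not prove uniqueness of the limit up to S-equivalence, or openness of K-semistability, so we do not construct the moduli space itself. We make no claim for polarizations that are not admissible.

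**Organization.** Section 2 fixes conventions on models and collects known results. Section 3 compares the CM degrees of two models and proves Theorem 1.4. Section 4 proves Theorem 1.2. Section 5 treats smooth families and gives an example.

## 2. Preliminaries on models and K-semistability

In Sections 2 and 3 the ground field $\Bbbk$ may be any algebraically closed field of characteristic zero.

### 2.1. Models and the CM degree

Let $t$ be a uniformizer of $\mathfrak o$, and fix an extension of its valuation to $\overline K$. An *extension* of $\mathfrak o$ is the valuation ring $\mathfrak o'$ of a finite extension $K'\subset\overline K$. A *model* of $(X,L)$ is a flat projective $\mathfrak o'$-scheme $\mathcal X$ with a relatively ample $\mathbb Q$-line bundle $\mathcal L$ and an identification of the generic fiber with $(X,L)_{K'}$.

Take two models over $\mathfrak o'$, and let $e$ be the ramification index. For sufficiently divisible $m$, the modules $H^0(\mathcal X_i,m\mathcal L_i)$ are lattices in the same vector space. Let $d(m)$ be the relative index of the second lattice in the first, measured as a length. Then $d(m)/e=b_0m^{n+1}+b_1m^n+\cdots$ is a polynomial. The *CM degree* is defined, up to an additive constant, by
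$$\mathrm{CM}(\mathcal X_1)-\mathrm{CM}(\mathcal X_2)=\frac{n!}{V}(n\mu b_0-2b_1).$$
We use the following standard facts; see [PT09, LX14, WX14].

**(a)** The CM degree is unchanged by base change, and by adding a rational multiple of the central fiber to $\mathcal L$.

**(b)** Normalization does not increase the CM degree, since it preserves $b_0$ and does not decrease $b_1$. After an extension, the normalization has reduced central fiber. It then stays normal under further extensions.

**(c)** Complete normal models over $\mathfrak o$ to normal families over a projective curve $\overline C$, in the same way away from $0$. By Riemann–Roch, up to a common constant,
$$V\cdot\mathrm{CM}(\mathcal X)=\frac{n\mu}{n+1}\mathcal L^{n+1}+K_{\mathcal X/\overline C}\cdot\mathcal L^n. \tag{2.1}$$

**(d)** Suppose that $kL$ is very ample. A basis of $H^0(X,kL)$ gives a point $z\in H(K)$ of a Hilbert scheme $H$, which is acted on by a projective linear group $G$. Each $\sigma\in G(K')$ gives a point $\sigma z\in H(K')=H(\mathfrak o')$, and hence a model $\mathcal X_\sigma$. These are the models *of exponent $k$*. Every model has this form for all sufficiently divisible $k$.

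The scheme $H$ carries a $G$-linearized $\mathbb Q$-line bundle $\Lambda$, the CM line bundle. The linearization gives a rational section of $(\sigma z)^*\Lambda\otimes z^*\Lambda^{-1}$. Its order at the closed point, divided by $e$, equals $\mathrm{CM}(\mathcal X_\sigma)-\mathrm{CM}(\mathcal X_{\mathrm{id}})$.

### 2.2. K-semistability

The definitions of models and of the CM degree, and fact (d), also apply over $\Bbbk[[s]]$. A polarized variety $(X,L)$ over $\Bbbk$ is *arc K-semistable* if every model of $(X,L)_{\Bbbk((s))}$ over $\Bbbk[[s]]$ has CM degree at least that of the product model.

Test configurations give such models, and for them the difference of CM degrees is the Donaldson–Futaki invariant $\mathrm{DF}$. The variety is *K-semistable* if $\mathrm{DF}\geq0$ for all test configurations.

### 2.3. Log Fano pairs

For a prime divisor $E$ over $X$, let $A_{X,B}(E)$ be its log discrepancy, and put
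$$S_L(E)=\frac1V\int_0^\infty\operatorname{vol}(L-xE)\,dx.$$
We call $E$ *dreamy* if $\bigoplus_{m,j}H^0(X,mL-jE)$ is finitely generated. Let $(X,B)$ be a log Fano pair with $-(K_X+B)\sim_{\mathbb Q}\kappa L$. We use three known results.

- The pair is K-semistable if and only if $A_{X,B}\geq\kappa S_L$ (the Fujita–Li criterion; see [Fu19]).
- If it is not K-semistable, the infimum of $A_{X,B}/S_L$ is attained by a dreamy divisor [LXZ22, Theorems 1.1 and 1.2].
- Suppose that it is K-semistable, and let $c<1$. For all sufficiently large and divisible $m$ and every basis $s_1,\dots,s_{N_m}$ of $H^0(X,mL)$, the pair $\big(X,\,B+\frac{c\kappa}{mN_m}\sum_j\operatorname{div}s_j\big)$ is klt [BlJ20].

The following lemma combines the volume estimate of Fujita and Liu [Li18] with the index bound of Xu–Zhuang.

**Lemma 2.1.** *Let $(X,L)$ be a polarized variety and $(X,B)$ a log Fano pair with $A_{X,B}\geq\kappa S_L$, where $\kappa>0$. There is $k=k(n,V,\kappa)$ such that $kL$ is very ample. Moreover $H^i(X,kL)=0$ for $i>0$.*

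*Proof.* Let $E$ be centered at a closed point $x$. We have $\operatorname{vol}(L-yE)\geq V-y^n\operatorname{vol}(\operatorname{ord}_E)$, and therefore
$$S_L(E)\geq\frac n{n+1}\Big(\frac{V}{\operatorname{vol}(\operatorname{ord}_E)}\Big)^{1/n}.$$
Hence the normalized volume satisfies $\widehat{\operatorname{vol}}(x,X,B)\geq(\frac{n\kappa}{n+1})^nV$. By [XZ21, Corollary 1.4], the Cartier index of $L$ at $x$ is at most $n^n/\widehat{\operatorname{vol}}(x,X,B)$. Kollár's effective base point freeness and very ampleness results [Ko93] now give $k$. The last assertion is Kawamata–Viehweg vanishing. ∎

## 3. Comparison of CM degrees

### 3.1. The comparison inequality

Let $(X,L)$ be defined over $K$, with an effective divisor $\Delta\sim_{\mathbb Q}-K_X-\lambda L$. Consider two normal models over $\mathfrak o$:

- $(\mathcal X,\mathcal L)$, with reduced central fiber $\sum_iF_i$;
- $(\hat{\mathcal X},\hat{\mathcal L})$, with integral central fiber $\hat F$.

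A hat on a divisor of $X$ denotes its closure in $\hat{\mathcal X}$. The divisor $\hat F$ is principal and is the only vertical prime divisor, so $\mathbb Q$-linear equivalences on $X$ extend to $\hat{\mathcal X}$. In particular $K_{\hat{\mathcal X}}+\hat\Delta\sim_{\mathbb Q}-\lambda\hat{\mathcal L}$ is $\mathbb Q$-Cartier.

Let $\mathcal Y$ be the normalized graph, with projections $p:\mathcal Y\to\mathcal X$ and $q:\mathcal Y\to\hat{\mathcal X}$. Put
$$P=p^*\mathcal L,\qquad Q=q^*\hat{\mathcal L},\qquad\Gamma=Q-P.$$
Then $\Gamma$ is a vertical $\mathbb Q$-Cartier divisor. By (a), we may assume that $\operatorname{ord}_{\hat F}\Gamma=0$. Since $-\Gamma$ is $q$-nef and $q_*\Gamma=0$, the negativity lemma gives $\Gamma\geq0$. Define
$$m_i=\frac{F_i\cdot\mathcal L^n}{V},\qquad\gamma_i=\operatorname{ord}_{F_i}\Gamma,\qquad a_i=A_{\hat{\mathcal X},\hat\Delta+\hat F}(F_i),$$
$$\mathcal E=\frac{Q^{n+1}-P^{n+1}}{(n+1)V}=\frac1{(n+1)V}\sum_{j=0}^n\Gamma\cdot P^j\cdot Q^{n-j}.$$
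The $m_i$ are positive and sum to $1$. Each term in the last sum is nonnegative, so
$$0\leq\min_i\gamma_i\leq\sum_im_i\gamma_i\leq(n+1)\mathcal E. \tag{3.1}$$
Put $N_m=h^0(X,mL)$. For sufficiently divisible $m$ we have $H^0(\mathcal X,m\mathcal L)\subset H^0(\hat{\mathcal X},m\hat{\mathcal L})$, and Riemann–Roch gives
$$\operatorname{length}\big(H^0(\hat{\mathcal X},m\hat{\mathcal L})/H^0(\mathcal X,m\mathcal L)\big)=(\mathcal E+o(1))\,mN_m. \tag{3.2}$$

The next proposition is the counterpart of the inequality between the Mabuchi and weighted Ding functionals in [Na26].

**Proposition 3.1.** *We have*
$$\mathrm{CM}(\mathcal X)-\mathrm{CM}(\hat{\mathcal X})\geq g\,\mathcal E+\sum_im_i(a_i-\lambda\gamma_i).$$

*Proof.* Complete the models as in (c), and let $\Delta_{\mathcal Y}$ be the closure of $\Delta$. Since $K_X+\Delta+\lambda L\sim_{\mathbb Q}0$, we can write
$$K_{\mathcal Y/\overline C}+\Delta_{\mathcal Y}+\lambda Q\sim_{\mathbb Q}\Xi+\Xi',$$
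where $\Xi$ lies over $0$ and $\Xi'$ lies in other fibers. Using a rational function on $\overline C$, we arrange that $\operatorname{ord}_{\hat F}\Xi=0$.

Over $\mathfrak o$, two $\mathbb Q$-linearly equivalent vertical divisors differ by a multiple of the fiber. Hence
$$\Xi=K_{\mathcal Y}+\Delta_{\mathcal Y}-q^*(K_{\hat{\mathcal X}}+\hat\Delta).$$
As $\operatorname{ord}_{F_i}t=1$, the coefficient of $F_i$ in $\Xi$ is $a_i$. It follows that
$$\Xi\cdot P^n=V\sum_im_ia_i,\qquad\Xi\cdot Q^n=0,\qquad\Xi'\cdot(P^n-Q^n)=0.$$
We also have $Q^{n+1}-Q\cdot P^n=(n+1)V\mathcal E-V\sum_im_i\gamma_i$. By (2.1) and the projection formula,
$$
\begin{aligned}
V\big(\mathrm{CM}(\mathcal X)-\mathrm{CM}(\hat{\mathcal X})\big)
&=-n\mu V\mathcal E+K_{\mathcal Y/\overline C}\cdot(P^n-Q^n)\\
&=Vg\,\mathcal E+V\sum_im_i(a_i-\lambda\gamma_i)+\Delta_{\mathcal Y}\cdot(Q^n-P^n).
\end{aligned}
$$
The last term equals $\sum_{j=0}^{n-1}\Gamma\cdot\Delta_{\mathcal Y}\cdot P^j\cdot Q^{n-1-j}$. It is nonnegative because $\Gamma$ is effective and vertical, $\Delta_{\mathcal Y}$ is effective and horizontal, and $P,Q$ are relatively nef. ∎

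### 3.2. Test configurations

**Proposition 3.2.** *Let $(X,L)$ be a $\lambda$-admissible, K-semistable polarized variety over $\Bbbk$. For every effective $\Delta\sim_{\mathbb Q}-K_X-\lambda L$, the pair $(X,\Delta)$ is klt and $A_{X,\Delta}\geq gS_L$.*

*Proof.* We first show that
$$A_{X,\Delta}(E)\geq gS_L(E)\quad\text{for every dreamy }E. \tag{3.3}$$
This is closely related to the formula of Dervan–Legendre [DL23] for the Donaldson–Futaki invariant.

The Rees algebra of the filtration by $\operatorname{ord}_E$ defines a normal test configuration $\hat{\mathcal X}$ with integral central fiber $\hat F$. The valuation $\operatorname{ord}_{\hat F}$ is the $\mathbb G_m$-invariant extension of $\operatorname{ord}_E$ with $\operatorname{ord}_{\hat F}t=1$, and the discrepancy of $\hat F$ over $(X,\Delta)\times\mathbb A^1$ is $A_{X,\Delta}(E)$; see [BHJ17, Fu19].

Apply Proposition 3.1 with $\mathcal X$ the product model, whose central fiber is a single divisor $F_1$. By construction $\operatorname{ord}_{\hat F}\Gamma=0$, and (3.2) gives $\mathcal E=S_L(E)$.

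The divisor $\Xi-\lambda\Gamma$ is $\mathbb Q$-linearly equivalent to $K_{\mathcal Y}+\Delta_{\mathcal Y}+\lambda P$. It therefore differs from the discrepancy divisor of the product pair by a multiple of the fiber. Its coefficients along $F_1$ and $\hat F$ are $a_1-\lambda\gamma_1$ and $0$, while the discrepancies are $0$ and $A_{X,\Delta}(E)$. Thus $a_1-\lambda\gamma_1=-A_{X,\Delta}(E)$, and
$$0\leq\mathrm{DF}(\hat{\mathcal X})\leq A_{X,\Delta}(E)-gS_L(E).$$
This proves (3.3).

Suppose that $(X,\Delta)$ is not klt. Choose a log Fano pair $(X,\Delta_0)$, and put $\Delta_\tau=(1-\tau)\Delta_0+\tau\Delta$. Each $-(K_X+\Delta_\tau)$ is ample for $\tau\in[0,1]$. Let $\tau\in(0,1]$ be the first value at which $(X,\Delta_\tau)$ is not klt, and choose $E$ with $A_{X,\Delta_\tau}(E)=0$. Then $A_{X,\Delta}(E)\leq0$.

For $\tau'$ slightly smaller than $\tau$, the pair $(X,\Delta_{\tau'})$ is log Fano and $A_{X,\Delta_{\tau'}}(E)<1$. By [BCHM10, Corollaries 1.4.3 and 1.3.2], $E$ is a divisor on a birational model of Fano type, so it is dreamy. This contradicts (3.3).

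Thus $(X,\Delta)$ is log Fano. If $\inf A_{X,\Delta}/S_L<g$, the pair is not K-semistable, because $g\leq\lambda$. The infimum is then attained by a dreamy divisor, again contradicting (3.3). ∎

*Proof of Theorem 1.4.* Combine Proposition 3.2 with Lemma 2.1 for $\kappa=g_0$. ∎

## 4. Proof of Theorem 1.2

Let $(X,L)$ be as in Theorem 1.2. After a finite extension of $K$, we may assume that $\Delta$ is defined over $K$. The main step is the following estimate, whose proof is given at the end of the section.

**Theorem 4.1.** *There is $k=k(n,V,g)$ with the following property. For every model $\mathcal X$, there is a model $\hat{\mathcal X}$ of exponent $k$, with normal and $\lambda$-admissible central fiber, such that*
$$\mathrm{CM}(\hat{\mathcal X})\leq\mathrm{CM}(\mathcal X).$$

Two further lemmas are needed. The first uses a compactification argument in the manner of [BHJ19, Section 5].

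**Lemma 4.2.** *The CM degree attains a minimum among the models of exponent $k$.*

*Proof.* Use the notation of (d), and regard $z$ as a morphism $C\to H$ from a smooth curve containing $0$. Choose a smooth variety $Y$, with a proper morphism $\pi:Y\to C$, such that:

- $Y$ contains $G\times(C\setminus\{0\})$ as the complement of a divisor $\sum_jB_j$;
- the map $(\sigma,c)\mapsto\sigma z(c)$ extends to a morphism $\Phi:Y\to H$.

The linearization trivializes $\Phi^*\Lambda\otimes\pi^*z^*\Lambda^{-1}$ away from $\sum_jB_j$. Write the divisor of this trivializing section as $\sum_j\beta_jB_j$, and write $\pi^*(0)=\sum_j\nu_jB_j$.

Suppose that $B_j$ dominates $C$. Take a formal arc in $Y_{\overline K}$ transversal to $B_j$ at a general point. It defines an element of $G(\overline K((s)))$. By (d), the corresponding model of $(X,L)_{\overline K}$ has CM degree $\beta_j$ relative to the product model. Arc K-semistability gives $\beta_j\geq0$.

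Now let $\sigma\in G(K')$. It extends to a morphism $\operatorname{Spec}\mathfrak o'\to Y$, which meets $B_j$ with some order $e_j\geq0$. If $e_j>0$ and $\nu_j=0$, then $B_j$ dominates $C$. Therefore, by (d),
$$\mathrm{CM}(\mathcal X_\sigma)-\mathrm{CM}(\mathcal X_{\mathrm{id}})=\frac{\sum_j\beta_je_j}{\sum_j\nu_je_j}\geq\min_{\nu_j>0}\frac{\beta_j}{\nu_j}.$$
Equality holds for an algebraic curve transversal at a general point to a component that realizes the minimum. ∎

The second lemma is a version of a familiar argument from geometric invariant theory; compare [WX14].

**Lemma 4.3.** *Suppose that a model $\mathcal X$ minimizes the CM degree among all models and has normal central fiber. Then this fiber is arc K-semistable.*

*Proof.* We may assume that $\mathcal X$ is defined over $\mathfrak o$. Suppose that the central fiber has a model over $\mathbb C[[s]]$ whose CM degree relative to the product model is $w<0$. Take a sufficiently divisible exponent, and let $z\in H(\mathfrak o)$ be the Hilbert point of $\mathcal X$. The destabilizing model is then $\sigma(s)z(0)$ for an invertible matrix $\sigma$ over $\mathbb C((s))$.

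Write a positive multiple of $\Lambda$ as a difference $A_1-A_2$ of very ample linearized line bundles. They embed $H$ in projective spaces of representations $U_1$ and $U_2$. Lift $z$ to primitive vectors $u_i(t)\in U_i\otimes\mathfrak o$. By (d), $w$ is a fixed positive multiple of
$$\operatorname{ord}_s\big(\sigma u_2(0)\big)-\operatorname{ord}_s\big(\sigma u_1(0)\big).$$
These orders do not change when $\sigma$ and the vectors are perturbed to sufficiently high order in $s$. We may therefore assume that the entries of $\sigma$ are Laurent polynomials, and we may replace $u_i(0)$ by $u_i(s^e)$ for $e\gg0$.

After the base change $t=s^e$, the point $\sigma(s)z(s^e)$ defines a model of $(X,L)$. Its CM degree is $\mathrm{CM}(\mathcal X)+w/e$, which contradicts minimality. ∎

*Proof of Theorem 1.2.* Take $k$ as in Theorem 4.1. By Lemma 4.2, some model minimizes the CM degree among models of exponent $k$. By Theorem 4.1, it minimizes among all models, and it can be replaced by a minimizer with normal, $\lambda$-admissible central fiber. This proves (1) and (3). Lemma 4.3 gives (2). ∎

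It remains to prove Theorem 4.1. By (b), we may assume that $\mathcal X$ is normal with reduced central fiber $\sum_iF_i$. After each base change we rename the base ring $\mathfrak o$ and its uniformizer $t$. This multiplies all differences of CM degrees by the same positive number. Fix
$$\kappa=\frac g4,\qquad\text{and an integer }N\geq\max\Big\{2\lambda,\ \frac{4n(n+1)\lambda}{g}\Big\}. \tag{4.1}$$

Choose $r\geq1$ such that $r\mathcal L$ is a relatively very ample line bundle. Let $s_1,\dots,s_N$ be general $\mathbb C$-linear combinations of a basis of $H^0(\mathcal X,r\mathcal L)$, and let $D_1,\dots,D_N$ be their divisors on $X$. By Proposition 3.2 and Bertini's theorem, we may assume that:

- no $s_j$ vanishes along a component $F_i$;
- at most $n$ of the $s_j$ vanish at any point of the central fiber;
- the pair $(X,\Delta+\sum_jD_j)$ is log canonical.

Put
$$D=\frac1{rN}\sum_jD_j,\qquad B=\Delta+(\lambda-\kappa)D.$$
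Then $-(K_X+B)\sim_{\mathbb Q}\kappa L$. The third condition gives $\operatorname{ord}_ED\leq A_{X,\Delta}(E)/N$ for every $E$. By Proposition 3.2, over $\overline K$ we have
$$A_{X,B}\geq\Big(1-\frac\lambda N\Big)A_{X,\Delta}\geq\frac g2S_L\geq\kappa S_L.$$
So $(X,B)$ is a K-semistable log Fano pair.

After a base change, let $\hat{\mathcal X}$ be the extension of $(X,B)$ given by Theorem 1.1. The closure $\hat L$ of $L$ satisfies $\kappa\hat L\sim_{\mathbb Q}-(K_{\hat{\mathcal X}}+\hat B)$, so it is $\mathbb Q$-Cartier and ample. Thus $\hat{\mathcal X}$ is a model of $(X,L)$.

**Lemma 4.4.** *The central fiber of $\hat{\mathcal X}$ is $\lambda$-admissible. The model has exponent $k$ for some $k=k(n,V,g)$.*

*Proof.* The normal variety $\hat F$ is a Cartier divisor, so $\hat{\mathcal X}$ is regular at the codimension one points of $\hat F$. Hence $L_0=\hat L|_{\hat F}$ is a Weil divisor class, and adjunction gives
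$$\hat\Delta|_{\hat F}\sim_{\mathbb Q}-K_{\hat F}-\lambda L_0.$$
The variety $\hat F$ is of Fano type, and flatness preserves $V$ and $\mu$. So $(\hat F,L_0)$ is $\lambda$-admissible.

Since $(\hat F,\hat B|_{\hat F})$ is K-semistable, Lemma 2.1 gives $k=k(n,V,\kappa)$ such that $kL_0$ is very ample with no higher cohomology. By inversion of adjunction, $(\hat{\mathcal X},\hat B)$ is klt, so $\mathcal O(k\hat L)$ is Cohen–Macaulay [KM98, Corollary 5.25]. Its restriction to $\hat F$ is therefore $S_2$, and so equals the invertible sheaf $\mathcal O(kL_0)$. By Nakayama's lemma and cohomology and base change, $k\hat L$ is Cartier and relatively very ample. ∎

We now use the notation of Section 3.1, with $\hat{\mathcal L}$ the twist of $\hat L$ for which $\operatorname{ord}_{\hat F}\Gamma=0$.

**Lemma 4.5.** *For every $i$,*
$$\operatorname{ord}_{F_i}\hat D\geq\gamma_i-\frac{n(n+1)}N\,\mathcal E.$$

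*Proof.* Put $c_j=\operatorname{ord}_{\hat F}(p^*\operatorname{div}s_j)\geq0$. The divisor $p^*\operatorname{div}s_j+r\Gamma$ is $\mathbb Q$-linearly equivalent to $rQ$, so it is the pull-back of its push-forward to $\hat{\mathcal X}$:
$$p^*\operatorname{div}s_j+r\Gamma=q^*(\hat D_j+c_j\hat F).$$
Taking coefficients along $F_i$ gives $\operatorname{ord}_{F_i}\hat D_j=r\gamma_i-c_j$. This number is nonnegative for every $i$, so (3.1) yields $c_j\leq r(n+1)\mathcal E$.

Moreover $c_j=0$ unless $s_j$ vanishes on the center of $\hat F$ in $\mathcal X$. This happens for at most $n$ indices $j$. Summing over $j$ and dividing by $rN$ proves the lemma. ∎

The last lemma uses bases compatible with two lattices together with inversion of adjunction, a technique of Blum–Xu [BX19].

**Lemma 4.6.** *For every $i$,*
$$a_i\geq(\lambda-\kappa)\operatorname{ord}_{F_i}\hat D+\kappa(\gamma_i-\mathcal E).$$

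*Proof.* Let $m$ be sufficiently large and divisible. By the elementary divisor theorem, there are a basis $\hat s_1,\dots,\hat s_{N_m}$ of $H^0(\hat{\mathcal X},m\hat{\mathcal L})$ and integers $d_j\geq0$ such that the sections $t^{d_j}\hat s_j$ form a basis of $H^0(\mathcal X,m\mathcal L)$.

As a section of $mQ=mP+m\Gamma$, each $t^{d_j}\hat s_j$ vanishes along $F_i$ to order at least $m\gamma_i$. Put $\Theta_m=\frac1{mN_m}\sum_j\operatorname{div}\hat s_j$. By (3.2),
$$\operatorname{ord}_{F_i}\Theta_m\geq\gamma_i-\frac{\sum_jd_j}{mN_m}=\gamma_i-\mathcal E+o(1).$$

By Serre vanishing, the $\hat s_j$ restrict to a basis of $H^0(\hat F,mL_0)$. Fix $c\in(0,1)$. Since $(\hat F,\hat B|_{\hat F})$ is K-semistable, the pair $(\hat F,(\hat B+c\kappa\Theta_m)|_{\hat F})$ is klt for large $m$. By inversion of adjunction, $(\hat{\mathcal X},\hat F+\hat B+c\kappa\Theta_m)$ is log canonical near $\hat F$. Nonnegativity of the log discrepancy of $F_i$ reads
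$$a_i\geq(\lambda-\kappa)\operatorname{ord}_{F_i}\hat D+c\kappa\operatorname{ord}_{F_i}\Theta_m.$$
Let $m\to\infty$ and then $c\to1$. ∎

Lemmas 4.5 and 4.6 and the choice (4.1) give
$$a_i-\lambda\gamma_i\geq-\Big(\kappa+\frac{n(n+1)\lambda}{N}\Big)\mathcal E\geq-\frac g2\,\mathcal E.$$
By Proposition 3.1,
$$\mathrm{CM}(\mathcal X)-\mathrm{CM}(\hat{\mathcal X})\geq\frac g2\,\mathcal E\geq0.$$
Together with Lemma 4.4, this proves Theorem 4.1 and completes the proof of Theorem 1.2. ∎

## 5. K-semistable reduction in the geometry of smooth families

### 5.1. Arcs on polarized manifolds

The following proposition is a consequence of known results. We include the deduction.

**Proposition 5.1.** *A K-semistable polarized complex manifold is arc K-semistable.*

*Proof.* Let $\mathrm M$ be the K-energy and $d_1$ the Darvas distance on Kähler potentials. We claim that for every $\varepsilon>0$ there is $C_\varepsilon$ such that
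$$\mathrm M(\varphi)\geq-\varepsilon\,d_1(0,\varphi)-C_\varepsilon. \tag{5.1}$$
If there is a cscK metric, this holds because $\mathrm M$ is bounded below [BB17].

In general, Trusiani [Tr26] proved that every non-Archimedean potential of finite energy is a strong limit of test configurations along which the non-Archimedean Mabuchi functional converges. K-semistability therefore makes this functional nonnegative on all such potentials. By Boucksom–Jonsson [BoJ25, Theorem C], the slope of $\mathrm M$ along a finite energy geodesic ray is either a value of this functional or $+\infty$. If (5.1) failed, convexity of $\mathrm M$ and compactness under an entropy bound would produce a geodesic ray of negative slope, as in [BBJ21, Section 2]. This proves the claim.

Now take a model given by a matrix $\sigma(s)$, with CM degree $w$ relative to the product model. As in Lemma 4.3, we may assume that the entries of $\sigma$ are Laurent polynomials. Let $\varphi_s$ be the corresponding Fubini–Study potential. Then $d_1(0,\varphi_s)=O(\log|s|^{-1})$.

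The standard asymptotic estimate for the K-energy [Ti97, PRS08, DR24] gives, in the usual normalization,
$$\mathrm M(\varphi_s)\leq(w+o(1))\log|s|^{-2}.$$
Indeed, on a resolution of the model, the fiberwise Fubini–Study volume forms are bounded by those induced by a smooth metric on the relative canonical bundle. The entropy term in the Chen–Tian formula is therefore bounded above, and the remaining terms have slopes given by (2.1). Comparing with (5.1) and letting $\varepsilon\to0$ gives $w\geq0$. ∎

*Proof of Corollary 1.3.* The family is defined over a countable algebraically closed subfield $\Bbbk_0\subset\mathbb C$. Choose an admissible K-semistable fiber over a point that is not defined over $\Bbbk_0$. This fiber is identified with the geometric generic fiber by an isomorphism of fields $\mathbb C\cong\overline K$. It is arc K-semistable by Proposition 5.1. Admissibility and arc K-semistability are algebraic conditions, so Theorem 1.2 applies. ∎

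### 5.2. Cubic surfaces

Let $X$ be a smooth cubic surface and $E\subset X$ a line. For rational $a\in(0,1)$, put $L=-K_X+aE$. Admissibility is unaffected by scaling $L$. With $\lambda=1/(1+a)$,
$$-K_X-\lambda L=\frac a{1+a}(-K_X-E),\qquad\mu=\frac{3+a}{(3-a)(1+a)},\qquad g=\frac{3-5a}{(3-a)(1+a)}.$$
The class $-K_X-E$ is that of a conic. Hence $L$ is admissible for $a<3/5$.

Smooth cubic surfaces are Kähler–Einstein and have finite automorphism group. By openness of the cscK condition, any family of them contains a nonempty open set of cscK fibers once $a$ is small. Corollary 1.3 then provides a K-semistable limit.

This limit is in general not the anticanonical one. Consider a Lefschetz degeneration to a nodal cubic, and pass to a double cover of the base. Let $E$ and $E'$ be two skew lines exchanged by the monodromy. They specialize to the same line through the node.

If the closure of $E$ in the family of cubics were $\mathbb Q$-Cartier, the closure of $E'$ would be too, by symmetry. Restriction to the nodal fiber would then give $(E-E')^2=0$, whereas $(E-E')^2=-2$. So the family of cubics is not a model of $(X,L)$, and Corollary 1.3 produces a different completion.
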